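\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,xspace}
\usepackage[shortlabels]{enumitem}
\setlist{noitemsep}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{claimproof}{\begin{proof}\renewcommand{\qedsymbol}{$\lrcorner$}}{\end{proof}}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\kPath}{\textsc{$k$-Path}\xspace}
\newcommand{\kCycle}{\textsc{$k$-Cycle}\xspace}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\BB}{\mathcal{B}}
\DeclareMathOperator{\torso}{torso}
\DeclareMathOperator{\cir}{circ}
\DeclareMathOperator{\mk}{mark}

\title{Turing Kernelization for Finding Long Paths\\ in General Graphs}
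\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A polynomial Turing kernel solves a parameterized problem in polynomial time, helped by an oracle for instances whose size is polynomial in the parameter. Whether undirected \kPath has one has been open since 2008. Jansen, Pilipczuk, and Wrochna gave a positive answer for graphs excluding a fixed topological minor~$H$, with an exponent depending on~$H$.

We prove that \kPath admits a polynomial Turing kernel on all undirected graphs, and that the same holds for finding a cycle of length at least~$k$. The kernel rests on a new reduction rule: a part of the graph that has at most~$k$ neighbors and contains no $k$-path can be shrunk to $k^{\Oh(1)}$ vertices while keeping a longest cycle. To find these vertices we decompose the part recursively along longest cycles, and show that every piece which the solution enters many times can be described with $\Oh(\log k)$ bits.
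\end{abstract}

\section{Introduction}

Picture an investigator who holds a huge graph and has only polynomial time to decide whether it contains a simple path on~$k$ vertices. She may write to a consultant, who solves any problem in NP immediately but keeps no records and refuses letters longer than a fixed polynomial in~$k$. No letter can describe more than a tiny fragment of the graph. Can she assemble the replies into an answer?

This is the question whether \kPath has a \emph{polynomial Turing kernel} (see Section~\ref{sec:turing} for the definition). A single letter is not enough unless $\mathrm{NP}\subseteq\mathrm{coNP/poly}$~\cite{BDFH09}. The version with many letters was posed in 2008~\cite{IWPEC08} and has become a central open problem on Turing kernelization~\cite{BFFLSV12,HKSWW15}. Hermelin et al.~\cite{HKSWW15} conjectured that problems hard for their class WK[1] have no polynomial Turing kernels, and showed that a multicolored variant of \kPath is such a problem. Jansen and Marx~\cite{JM15} used the non-existence of a polynomial Turing kernel for \kPath itself as a working assumption.

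Positive answers have so far required a restricted input. Jansen~\cite{Jansen17} handled planar, bounded-degree, claw-free, and $K_{3,t}$-minor-free graphs. Jansen, Pilipczuk, and Wrochna~\cite{JPW19} handled all graphs that exclude a fixed graph~$H$ as a topological minor, with queries of size $k^{\Oh_H(1)}$ and running time $k^{\Oh_H(1)}n^2m$. They also allowed a given modulator to such a class, with its size as a second parameter. To our knowledge this is the state of the art; see also the discussion in~\cite{ALSX26}.

\subparagraph{Our results}
We remove all restrictions on the graph. In the \kCycle problem one asks for a cycle of length at least~$k$.

\begin{theorem}\label{thm:main}
The \kPath and \kCycle problems on general undirected graphs admit polynomial Turing kernels. On a graph with $n$ vertices and $m$ edges, the kernels run in deterministic time $k^{\Oh(1)}\cdot n+\Oh(m)$ and make $k^{\Oh(1)}\cdot n$ oracle calls, each of size $k^{\Oh(1)}$.
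\end{theorem}

All exponents are absolute constants. The theorem therefore yields both main theorems of~\cite{JPW19} with no dependence on~$H$ or on a modulator, and it answers the question about chordal graphs raised there.

Neither colors nor directions can be added unless all of WK[1] has polynomial Turing kernels. For colors this is shown in~\cite{HKSWW15}. For directions it follows from a recent reduction of Ajaykrishnan, Lokshtanov, Saurabh, and Xue~\cite{ALSX26}. They map $q$-clique instances on $n$ vertices to \textsc{Directed $k$-Path} with $k=\Oh(q^2\log n)$, and the clique problem with parameter $q\log n$ is WK[1]-hard~\cite{HKSWW15}.

\subparagraph{Techniques}
It suffices to treat cycles. Depth-first search either finds a solution or exposes a set~$A$ of any desired size, up to a factor of about two, that has few neighbors. We show how to mark $k^{\Oh(1)}$ vertices of~$A$, independently of~$|A|$, so that some longest cycle~$L$ avoids the unmarked ones. The boundary of~$A$ does not have constant size, so we cannot afford one witness for every way in which $L$ might cross~$A$. Three ingredients take the place of this enumeration.

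The first is a recursive decomposition of~$A$ into \emph{pieces}. In one step we delete a set of vertices that guards a longest cycle of the current 3-connected part, and pass to the 3-connected parts of the remainder. A step that adds many vertices to the boundary is matched by a large drop in the circumference. Consequently, the \emph{product} of the numbers of new boundary vertices along a branch is polynomial in~$k$. No structure theorem for excluded minors is needed.

The second is an exchange argument. Suppose that $L$ crosses a connected piece from $a$ to $b$, and again from $a'$ to $b'$. Then the piece must be among the best available ones either for joining $a$ to $a'$, or for joining $b$ to $b'$. Otherwise the two crossings could be re-paired through other pieces into a longer cycle. Here we use that the graph is undirected and uncolored.

The third is an encoding argument. By the exchange, two suitable boundary vertices and a rank identify a piece several levels further down. We choose a sequence of such jumps whose total description has $\Oh(\log k)$ bits. Hence only $k^{\Oh(1)}$ pieces are candidates for being crossed many times, and the rest of~$A$ can be handled by enumeration.

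Several tools come from earlier work. Jansen~\cite{Jansen17} introduced the use of Tutte decompositions and of oracle-driven reduction rules for this problem. Traverses, and the combination of path packings with ancestor marking in Section~\ref{sec:marking}, are adapted from~\cite{JPW19}. Detours around a longest cycle and the 2-opt move are classical. Detours through biconnected components, re-pairing of subpaths, and lexicographically canonical solutions also appear in the subexponential algorithm of~\cite{ALSX26}.

\subparagraph{Organization}
Section~\ref{sec:prelims} collects preliminaries. Section~\ref{sec:turing} states the reduction rule, derives Theorem~\ref{thm:main} from it, and gives the exchange arguments. We build the decomposition in Section~\ref{sec:dec}, count the frequently crossed pieces in Section~\ref{sec:count}, and prove the reduction rule in Section~\ref{sec:marking}.

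\section{Preliminaries}\label{sec:prelims}

\paragraph{Notation.}
Graphs are finite, simple, and undirected, and logarithms are binary. The length $|P|$ of a path or cycle is its number of edges, while a \emph{$k$-path} is a path on $k$ vertices. We write $\cir(F)$ for the maximum length of a cycle in~$F$, with $\cir(F)=0$ for forests. A 2-connected graph has at least three vertices, and a 3-connected graph has at least four. An \emph{$X$--$Y$ path} meets $X$ only in its first vertex and $Y$ only in its last; it may be a single vertex. We identify a subgraph with its vertex set when this causes no confusion.

We use the following classical facts. The first follows by linking the two vertices to a longest cycle with Menger's theorem and taking the longer arc.

\begin{theorem}\label{thm:classic}
\begin{enumerate}[(a)]
\item Any two distinct vertices of a 2-connected graph $B$ are joined by a path of length at least $\cir(B)/2$.
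\item \textup{(Dirac~\cite{Dirac52})} A 2-connected graph containing a $k^2$-path has a cycle of length at least~$k$.
\item \textup{(Bondy and Locke~\cite{BL81})} Every path in a 3-connected graph $H$ has length at most $\frac52\cir(H)$.
\end{enumerate}
\end{theorem}

\paragraph{Torsos and 3-blocks.}
For $U\subseteq V(F)$, the graph $\torso(F,U)$ has vertex set $U$, and $u,v$ are adjacent in it if $F$ has a path from $u$ to $v$ with no internal vertex in~$U$. Listing the vertices of $U$ along a path of $F$ gives a path in the torso, called its \emph{projection}. For $S\subseteq U$, two vertices of $U\setminus S$ are connected in $F-S$ if and only if they are connected in $\torso(F,U)-S$. For $U'\subseteq U$ we have $\torso(\torso(F,U),U')=\torso(F,U')$.

A set $Z\subseteq V(F)$ is \emph{inseparable} in $F$ if $|Z|\ge4$ and, for every set $S$ of at most two vertices, $Z\setminus S$ lies in one component of $F-S$. Such a set stays inseparable in supergraphs of~$F$, and in $\torso(F,U)$ for $U\supseteq Z$. A \emph{3-block} is a maximal inseparable set.

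Let $B$ be a 3-block. Then $\torso(F,B)$ is 3-connected. Moreover, every component of $F-B$ has at most two neighbors. Otherwise it would contain a vertex $v$ with three paths to $B$ sharing only~$v$, and $B\cup\{v\}$ would be inseparable. Hence a path or cycle of $\torso(F,B)$ can be \emph{lifted} to a path or cycle of~$F$ that is at least as long: replace each edge $uv\notin E(F)$ by a path through a component of $F-B$ with neighborhood $\{u,v\}$.

\paragraph{Tutte decompositions.}
Let $(T,\beta)$ be a rooted tree decomposition of~$F$. For a non-root node $x$, let $\sigma(x)$ be the intersection of the bag $\beta(x)$ with the bag of its parent. Let $\alpha(x)$ be the union of the bags in the subtree of~$x$, minus $\sigma(x)$.

\begin{theorem}[Tutte~\cite{Tutte66}; Hopcroft and Tarjan~\cite{HT73}]\label{thm:tutte}
For every graph $F$ one can compute in polynomial time a rooted tree decomposition $(T,\beta)$ with an empty root bag such that:
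\begin{enumerate}[(i)]
\item for every non-root node $x$, the set $\alpha(x)$ is nonempty and connected, $N_F(\alpha(x))=\sigma(x)$, and $|\sigma(x)|\le2$;
\item every bag with at least four vertices is a 3-block, and every 3-block is a bag.
\end{enumerate}
\end{theorem}

This is the decomposition of~\cite[Theorem~1]{Jansen17}, made connected as in~\cite[Section~2]{JPW19}. The latter procedure only shrinks bags and adhesions. It preserves~(ii), because in any tree decomposition of adhesion at most two, an inseparable set lies in a bag and distinct nodes share at most two vertices. We call the result a \emph{Tutte decomposition}.

If neither of $x,x'$ is an ancestor of the other, then $\alpha(x)$ is disjoint from $\alpha(x')\cup\sigma(x')$. The components of $F-\beta(x)$ inside $\alpha(x)$ are the sets $\alpha(y)$ for the children $y$ of~$x$. All other components have their neighbors in~$\sigma(x)$.

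\section{Turing kernels}\label{sec:turing}

\subsection{Definitions and the oracle}

A \emph{polynomial Turing kernel} for a parameterized problem decides an instance with parameter $k$ in polynomial time, using an oracle for instances of the same problem whose size and parameter are $k^{\Oh(1)}$. Both of our problems are NP-complete. So, as in~\cite{JPW19}, we may let the oracle answer arbitrary NP questions of size $k^{\Oh(1)}$.

By binary search and self-reduction, such an oracle also finds a witness that maximizes a polynomial-time computable integer objective. We use this without further comment to compute longest cycles, optimal paths, and optimal systems of paths.

\subsection{The reduction rule}

\begin{theorem}\label{thm:rule}
There are a constant $c$ and an algorithm with an NP oracle that do the following. Let $G$ be a graph, $k\ge2$, and $A\subseteq V(G)$ a nonempty set such that $|N(A)|\le k$ and $G[A]$ has no $k$-path. Given $k$, $A$, and $G[N[A]]$, the algorithm computes in time $(k+|A|)^{\Oh(1)}$ a set $M\subseteq A$ with $|M|\le k^c$ such that
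\[
\cir(G)>\cir(G[N[A]])\quad\Longrightarrow\quad \cir\bigl(G-(A\setminus M)\bigr)=\cir(G).
\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main} from Theorem~\ref{thm:rule}]
For $k\ge2$, a graph has a $k$-path if and only if adding a universal vertex creates a cycle of length at least $k+1$. So it suffices to solve \kCycle, which we do separately in each 2-connected component~$G$. Put $q=k^2$ and $p=q^c$.

Compute a depth-first search tree of~$G$. If some path from the root has $q$ vertices, answer yes by Theorem~\ref{thm:classic}(b). Otherwise process the vertices in postorder, ensuring that at most $p$ proper descendants of a vertex remain in the graph once it has been processed.

To process~$u$, start with $A=\emptyset$. For each child of $u$ in turn, add the child and its remaining descendants to~$A$. Whenever this makes $|A|>p$, we shrink $A$ as follows. We have $|A|\le2p+1$. Also $|N(A)|\le q$, since $N(A)$ lies on the tree path from the root to~$u$. Ask the oracle whether $G[A]$ has a $q$-path, and whether $G[N[A]]$ has a cycle of length at least~$k$. In both cases the answer to the instance is yes; in the first we apply Theorem~\ref{thm:classic}(b) to the original component. Otherwise apply Theorem~\ref{thm:rule} with parameter~$q$, and delete $A\setminus M$ from $G$ and from~$A$. If the graph had a cycle of length at least~$k$, it still has one.

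When the root has been processed, at most $p+1$ vertices remain, and one query decides the instance. Each shrinking step deletes a vertex. It takes time $k^{\Oh(1)}$ if every vertex stores its fewer than $q$ neighbors among its ancestors. The bounds follow.
\end{proof}

\subsection{Traverses and exchange arguments}

The rest of the paper proves Theorem~\ref{thm:rule}. Fix $G$, $A$, and $k$ as in its statement, with $\cir(G)>\cir(G[N[A]])$. From now on, \emph{computing} means computing from $G[N[A]]$ in time $(k+|A|)^{\Oh(1)}$ with an NP oracle.

Order the edges of $G[N[A]]$, and extend the order arbitrarily to $E(G)$. An edge set is \emph{better} than another if it is larger, or if it has the same size and contains the first edge of their symmetric difference. This is a total order, and it is unaffected by adding the same disjoint edges to both sets. Let $L$ be the best cycle of~$G$, with a fixed orientation. It is a longest cycle, and our goal is to compute $M\supseteq V(L)\cap A$. The cycle $L$ is used only in the analysis.

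As $L$ is not contained in $N[A]$, it has at least two vertices outside~$A$.

\begin{definition}
For $C\subseteq A$, a \emph{$C$-path} is a path with both ends outside~$C$ and with nonempty interior contained in~$C$. Let $d_C(u,v)$ be the maximum length of a $C$-path from $u$ to $v$, or $-\infty$ if there is none. A \emph{traverse} of $C$ is a $C$-path contained in~$L$. It is directed from its \emph{tail} to its \emph{head}.
\end{definition}

The interiors of the traverses of $C$ partition $V(L)\cap C$. A vertex is the tail of at most one traverse of $C$, and the head of at most one. In particular, $A$ has at most $k$ traverses, and
\begin{equation}\label{eq:size}
|V(L)\cap A|<k^2 .
\end{equation}

Sets with few traverses are handled by enumeration.

\begin{lemma}\label{lem:mark}
Given $C\subseteq A$ and $R\subseteq N[A]$, we can compute a set $\mk(C,R)\subseteq C$ of size $(k+|R|)^{\Oh(1)}$ with the following property. If $C$ has at most eight traverses, and all their ends lie in~$R$, then $V(L)\cap C\subseteq\mk(C,R)$.
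\end{lemma}
\begin{proof}
For each list of at most eight pairs from $R\setminus C$, compute the best system of $C$-paths with disjoint interiors that joins these pairs, if one exists. Mark its fewer than $8k$ internal vertices. Replacing the traverses of $C$ by any system with the same pairs of ends turns $L$ into a cycle. Hence the traverses form the best system for their list.
\end{proof}

For sets with many traverses we use a second exchange.

\begin{lemma}\label{lem:exchange}
Let $\FF$ be a family of disjoint subsets of $A$, and let $C\in\FF$ be connected. Call a pair $\{u,v\}$ of distinct vertices of $N(C)$ \emph{tight} if at most one set $D\in\FF$ is disjoint from $L$ and satisfies $d_D(u,v)\ge d_C(u,v)$. Then for any two distinct traverses of~$C$, their tails or their heads form a tight pair.
\end{lemma}
\begin{proof}
Let the traverses be $Q$ from $a$ to $b$ and $Q'$ from $a'$ to $b'$. Then $a\ne a'$ and $b\ne b'$. Take a shortest path $R$ in $G[C]$ between the interiors of $Q$ and~$Q'$. The union $Q\cup R\cup Q'$ contains a $C$-path from $a$ to $a'$ and a $C$-path from $b$ to $b'$, whose lengths sum to $|Q|+|Q'|+2|R|$. Hence
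\[
d_C(a,a')+d_C(b,b')>|Q|+|Q'| .
\]
Suppose that neither pair is tight. Then there are distinct $D,D'\in\FF$, both disjoint from~$L$, with $d_D(a,a')\ge d_C(a,a')$ and $d_{D'}(b,b')\ge d_C(b,b')$. Deleting the interiors of $Q$ and $Q'$ from $L$ leaves a path from $b$ to $a'$ and a path from $b'$ to~$a$, each possibly a single vertex. Together with a longest $D$-path from $a'$ to $a$ and a longest $D'$-path from $b'$ to~$b$, they form one cycle. It is longer than~$L$, a contradiction.
\end{proof}

\section{Decomposing along longest cycles}\label{sec:dec}

In this section we prove the following theorem. The pieces of two children with different labels may overlap.

\begin{theorem}\label{thm:dec}
We can compute a rooted tree $\TT$ with the following data.
\begin{itemize}
\item Each node $s$ has a \emph{piece} $C_s\subseteq A$, a \emph{core} $B_s\subseteq A$, and a set $X_s\subseteq C_s$. At the root, the piece and the core equal~$A$.
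\item Each non-root node $t$ has an integer \emph{label}, which is at least two, and a set $\sigma_t\subseteq A$ of at most two vertices.
\item For each node $s$ and each label $\nu$ of one of its children, there is a set $Y_{s,\nu}\subseteq C_s$ with $|Y_{s,\nu}|\le\nu-2$.
\end{itemize}
The following hold for every node $s$ and label~$\nu$.
\begin{enumerate}[label=\textup{(D\arabic*)}]
\item\label{D1} The pieces of the children of $s$ with label $\nu$ are disjoint, nonempty, connected subsets of~$C_s$.
\item\label{D2} Every such child $t$ satisfies $N(C_t)\cap C_s\subseteq Y_{s,\nu}\cup\sigma_t$ and $B_t\subseteq C_t\cup\sigma_t$.
\item\label{D3} For every path $R$ in $G[C_s]$, the intersections of $R$ with the pieces of these children have at most $\nu$ components in total.
\item\label{D4} The product of the labels on the path from the root to $s$ is $k^{\Oh(1)}$, and $|X_s|\le k^{\Oh(1)}$.
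\item\label{D5} If $Z\subseteq B_s$ is inseparable in $G[C_s\setminus X_s]$, then $Z\subseteq B_t$ for some child $t$ of~$s$.
\end{enumerate}
\end{theorem}

\subsection{Separating long cycles from a longest cycle}

In this subsection $H$ is a 3-connected graph and $P$ is a longest cycle of~$H$, of length~$\lambda$.

\begin{lemma}\label{lem:detour}
Let $B$ be a 2-connected subgraph of $H-V(P)$. If $H$ has $h\ge2$ disjoint $B$--$P$ paths, then $\cir(B)\le2\lambda/h$.
\end{lemma}
\begin{proof}
Two of the paths end at distance at most $\lambda/h$ along~$P$. By Theorem~\ref{thm:classic}(a), their first vertices are joined in $B$ by a path of length at least $\cir(B)/2$. Replacing the short arc of $P$ by this detour cannot give a longer cycle.
\end{proof}

The next lemma guards $P$ against all long cycles at once. The size of the guard does not depend on~$\lambda$.

\begin{lemma}\label{lem:cover}
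For every integer $g\ge1$ there is a set $Y\subseteq V(H)$ of size $\Oh(g^5)$ with the following property. If $D$ is a cycle in $H-V(P)-Y$ with $|D|\ge\lambda/g$, then $H-Y$ has no three disjoint $D$--$P$ paths. Such a set can be found in polynomial time with an NP oracle.
\end{lemma}
\begin{proof}
An \emph{ear} is a path of length at least $\lambda/(2g)$ with both ends on $P$ and with nonempty interior disjoint from~$P$.

We first show that there are at most $50g^4$ pairwise disjoint ears. Partition $V(P)$ into at most $2g$ arcs, each with at most $\lceil\lambda/(2g)\rceil$ vertices. No ear has both ends in one arc, since it would then give a longer cycle. So among $e$ disjoint ears, at least $e/(2g^2)$ join the same two arcs. By the Erd\H{o}s--Szekeres theorem~\cite{ES35}, at least $\sqrt{e/(2g^2)}$ of these have their ends in monotone order on both arcs. A path zigzagging between the two arcs contains all of them. Theorem~\ref{thm:classic}(c) now gives $\sqrt{e/(2g^2)}\cdot\lambda/(2g)\le5\lambda/2$, that is, $e\le50g^4$.

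Choose a root vertex in each component of $H'=H-V(P)$. For a 2-connected component $B$ of~$H'$, let $c_B$ be its vertex closest to the root. Let $U_B$ be the component of $H'-c_B$ that contains $B-c_B$. If another 2-connected component $B'$ meets~$U_B$, then $U_{B'}\subsetneq U_B$. A \emph{$B$-ear} is an ear that meets $B$ and has its interior in $U_B\cup\{c_B\}$.

Start with $Y=\emptyset$, and process the 2-connected components $B$ with $\cir(B)\ge\lambda/g$ by non-decreasing~$|U_B|$. If $H-Y$ contains a $B$-ear, record one. In that case add to $Y$ the ends of the ear, the vertex~$c_B$, and a minimum set meeting all $B$--$P$ paths of~$H$. By Menger's theorem and Lemma~\ref{lem:detour}, this adds at most $2g+3$ vertices.

The recorded ears are disjoint. Indeed, a $B'$-ear recorded after a $B$-ear avoids $c_B$ and the ends of the earlier ear. If it met~$U_B$, its whole interior would lie in~$U_B$. Then $B'$ would meet $U_B$ and would have been processed before~$B$. Hence $|Y|\le50g^4(2g+3)$.

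Finally, suppose that a cycle $D$ as in the statement has three disjoint paths to $P$ in $H-Y$. Let $B$ be the 2-connected component of $H'$ containing~$D$. No $B$-ear was recorded, as otherwise $Y$ would meet these paths. But two of the three paths avoid~$c_B$. Together with the longer arc of $D$ between them, they form a $B$-ear in $H-Y$. This is a contradiction.
\end{proof}

\subsection{Construction of the tree}

Each node of $\TT$ carries a \emph{state} $(C,H,W)$. Here $C\subseteq A$ is its piece, $H$ is a 3-connected graph, and $W\subseteq V(H)$ has at most six vertices. We require
\begin{equation}\label{eq:state}
V(H)\setminus W\subseteq C\qquad\text{and}\qquad H-W=\torso\bigl(G[C\setminus W],\,V(H)\setminus W\bigr).
\end{equation}
At the root, $C=A$, and $H$ is obtained from $G[A]$ by adding a set $W$ of three new universal vertices. Note that this graph has circumference at most~$3k$.

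\paragraph{Scales.}
Consider a node $s$ with state $(C,H,W)$. Compute a longest cycle $P$ of~$H$, and let $\lambda=|P|$. The \emph{scales} are $g=1,2,4,\dots,g^*$, where $g^*$ is the least power of two with $g^*\ge\lambda$. Let $Y_g$ be the union of $W$ and the sets given by Lemma~\ref{lem:cover} for all scales up to~$g$. For $g=g^*$ we also add $V(P)$. The sets $Y_g$ are nested and $|Y_g|=\Oh(g^5)$. Put $X_s=Y_{g^*}\cap C$ and $F_g=H-Y_g$. By~\eqref{eq:state},
\begin{equation}\label{eq:Fg}
F_g=\torso\bigl(G[C\setminus Y_g],\,V(H)\setminus Y_g\bigr).
\end{equation}

\paragraph{Children.}
For each scale $g$, compute a Tutte decomposition of~$F_g$. Consider a node $x$ of this decomposition whose bag is a 3-block, and let $K_x=\torso(F_g,\beta(x))$. Among all sets $W_x$ with $\sigma(x)\subseteq W_x\subseteq\beta(x)$ and $|W_x|\le6$, choose one minimizing $\mu(x):=\cir(K_x-W_x)$. Call $x$ \emph{admissible} if
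\begin{equation}\label{eq:adm}
\mu(x)\le\min\{2\lambda/3,\ 2\lambda/g\}.
\end{equation}
For each admissible~$x$, let $C_x$ be the component of $G[C\setminus Y_g]-\sigma(x)$ containing $\alpha(x)$. By~\eqref{eq:Fg} it is well defined, and
\begin{equation}\label{eq:Cx}
C_x\cap V(H)=\alpha(x).
\end{equation}
We give $s$ a child $t$ with state $(C_x,K_x,W_x)$, core $B_t=\beta(x)$, and $\sigma_t=\sigma(x)$.

This is a valid state. We have $\beta(x)\setminus W_x\subseteq\alpha(x)\subseteq C_x$ and $K_x=\torso(G[C\setminus Y_g],\beta(x))$. A path of $G[C\setminus Y_g]$ between two vertices of $\beta(x)\setminus W_x$ with no internal vertex in $\beta(x)$ avoids $W_x\supseteq\sigma(x)$, so it stays in $C_x\setminus W_x$. Thus~\eqref{eq:state} holds for the child.

\paragraph{Labels.}
For admissible $x$, put $\ell(x)=\max\{3,\mu(x)\}$. Let $\gamma(x)$ be the least power of two that is at least $\max\{2,\lambda/\ell(x)\}$. Since $\ell(x)\le\lambda$ and $g<2\lambda$, condition~\eqref{eq:adm} gives
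\begin{equation}\label{eq:gamma}
\gamma(x)\le2\lambda/\ell(x)\qquad\text{and}\qquad g\le6\lambda/\ell(x)\le6\gamma(x).
\end{equation}
If $S\subseteq\sigma(x)$ and $|S|\le1$, then $K_x-S$ is 2-connected and has circumference at least $\ell(x)$. By Theorem~\ref{thm:classic}(a),
\begin{equation}\label{eq:long}
\text{any two vertices of $K_x-S$ are joined in it by a path of length at least }\max\Bigl\{2,\frac{\lambda}{2\gamma(x)}\Bigr\}.
\end{equation}
Let $\iota(x)$ be the number of admissible proper ancestors of~$x$, in the same Tutte decomposition, that have the same value of~$\gamma$.

\begin{claim}\label{cl:chain}
$\iota(x)\le10\gamma(x)$.
\end{claim}
\begin{claimproof}
Put $\gamma=\gamma(x)$ and $p=\iota(x)$, and assume $p\ge1$. List $x$ and its counted ancestors from the top down as $x_0,x_1,\dots,x_p$. For $i\ge1$, the set $\alpha(x_i)$ is a proper subset of the connected set $\alpha(x_0)$, so $\sigma(x_i)\neq\emptyset$. We prove the following by downward induction on $i\ge1$.
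\begin{quote}
If $y$ is $x_i$ or a non-root ancestor of it, and $a\in\sigma(y)$, then $F_g$ has a path of length at least $(p-i+1)\lambda/(4\gamma)$ that starts at $a$ and has all its other vertices in $\alpha(y)$.
\end{quote}
For $i=1$ and $y=x_1$, Theorem~\ref{thm:classic}(c) then gives $p\lambda/(4\gamma)\le5\lambda/2$, as required.

We may assume $y=x_i$. Indeed, $\alpha(y)$ is connected and adjacent to~$a$, so we can first walk from $a$ inside $\alpha(y)\setminus\alpha(x_i)$ until we are at a vertex of $\sigma(x_i)$. Put $S=\sigma(x_i)\setminus\{a\}$. If $i=p$, lift a path of $K_{x_i}-S$ that starts at $a$ and is given by~\eqref{eq:long}.

If $i<p$, let $z$ be the child of $x_i$ on the way to $x_{i+1}$. Since $\alpha(z)$ is a proper subset of the connected set $\alpha(x_i)$, there is a vertex $a'\in\sigma(z)\setminus\sigma(x_i)$. Take a path from $a$ to $a'$ in $K_{x_i}-S$ as in~\eqref{eq:long}, and drop its last edge if both ends of that edge lie in $\sigma(z)$. The resulting path ends in $\sigma(z)$ and has length at least $\lambda/(4\gamma)$. It has no edge inside $\sigma(z)$ or inside $\sigma(x_i)$. Its lift therefore lies in $\{a\}\cup(\alpha(x_i)\setminus\alpha(z))$. Extend the lift into $\alpha(z)$ by the induction hypothesis for $i+1$ and~$z$.
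\end{claimproof}

By~\eqref{eq:gamma} and Claim~\ref{cl:chain}, only $\Oh(\gamma^2)$ triples $(\gamma,g,\iota)$ can occur with a given first entry, and for each of them $|Y_g|=\Oh(\gamma^5)$. Recall that $\gamma\geq 2$ is a power of two. So for a large enough absolute constant $c_1$, we can encode the triples injectively by integers $\nu$ such that
\begin{equation}\label{eq:label}
(|Y_g|+1)(5\gamma+6)\le\gamma^{c_1}\le\nu<(2\gamma)^{c_1}.
\end{equation}
The label of the child given by $x$ is the code $\nu$ of $(\gamma(x),g,\iota(x))$, and we set $Y_{s,\nu}=Y_g\cap C$. This completes the construction.

\subsection{Proof of Theorem~\ref{thm:dec}}

Property~\ref{D2} and the bound on $|Y_{s,\nu}|$ are immediate.

\paragraph{Property~\ref{D1}.}
Two children with the same label come from nodes $x,x'$ of the same Tutte decomposition, and neither node is an ancestor of the other. By~\eqref{eq:Cx}, the connected set $C_x$ avoids $Y_g\cup\sigma(x')$. So if it met $C_{x'}$, it would be contained in $C_{x'}$. This is impossible, since $\alpha(x)$ is disjoint from $\alpha(x')=C_{x'}\cap V(H)$.

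\paragraph{Property~\ref{D3}.}
Let $\nu$ encode $(\gamma,g,\iota)$. Deleting $Y_g$ splits $R$ into at most $|Y_g|+1$ paths. By~\eqref{eq:label}, it suffices to show that each such path $R'$ contributes at most $5\gamma+6$ components.

At most two pieces $C_x$ contain an end of~$R'$. Each of them contributes at most three components, since $|\sigma(x)|\le2$. Suppose that $R'$ meets $e$ other pieces. For each of these, $\sigma(x)$ has two vertices, and $R'$ meets $C_x$ exactly in the interior of its subpath between them. So each contributes one component.

Project $R'$ to~$F_g$. For each of the $e$ nodes~$x$, replace the subpath between the two vertices of $\sigma(x)$ by the lift of a path given by~\eqref{eq:long} with $S=\emptyset$. That path has length at least two, so its lift has its interior in $\alpha(x)$. The replaced subpaths are edge-disjoint, and the sets $\alpha(x)$ are disjoint and avoid the rest of the projection. We thus obtain a path of length at least $e\lambda/(2\gamma)$ in~$H$. Theorem~\ref{thm:classic}(c) gives $e\le5\gamma$.

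\paragraph{Property~\ref{D4}.}
Consider a path $s_0,\dots,s_d$ from the root, with states $(C_j,H_j,W_j)$ and $\lambda_j=\cir(H_j)$. Let $\gamma_j$ and $\mu_j=\cir(H_j-W_j)$ be the values used when $s_j$ was created. Cycles of $H_{j+1}$ lift to cycles of $H_j-W_j$. Hence $\lambda_{j+1}\le\lambda_j\le3k$, and for $1\le j<d$ condition~\eqref{eq:adm} gives $\lambda_{j+1}\le\mu_j\le\frac23\lambda_{j-1}$. By~\eqref{eq:gamma},
\[
2\gamma_j\le\frac{4\lambda_{j-1}}{\lambda_{j+1}}\le\Bigl(\frac{\lambda_{j-1}}{\lambda_{j+1}}\Bigr)^{5}\quad(1\le j<d),\qquad 2\gamma_d\le4\lambda_0 .
\]
The product telescopes, giving $\prod_j2\gamma_j\le4\lambda_0^{11}$. By~\eqref{eq:label}, the product of the labels is $k^{\Oh(1)}$. Moreover, $|X_{s_d}|=\Oh(\lambda_d^5)=\Oh(k^5)$.

It follows that the sequence of labels leading to a node can be written with $\Oh(\log k)$ bits. By~\ref{D1}, nodes with the same sequence have disjoint nonempty pieces. So $\TT$ has at most $k^{\Oh(1)}|A|$ nodes, and the construction runs within the required time.

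\paragraph{Property~\ref{D5}.}
The set $Z$ avoids every $Y_g$, and by~\eqref{eq:Fg} it is inseparable in every~$F_g$. Let $g$ be the least scale for which some set $S$ of at most two vertices meets all $Z$--$P$ paths in~$F_g$. The scale $g^*$ qualifies, with $S=\emptyset$. Let $x$ be the node of the Tutte decomposition of $F_g$ whose bag $B$ is the 3-block containing~$Z$. It suffices to show that $x$ is admissible.

Let $W'$ consist of $\sigma(x)$, of $S\cap B$, and of the neighbors of all components of $F_g-B$ that meet~$S$. Then $|W'|\le6$, so $\mu(x)\le\cir(K_x-W')$. Take any cycle of $K_x-W'$, and let $D$ be its lift to~$F_g$. Then $D$ avoids $S$ and has at least three vertices in~$B$. The set $B\setminus S$ lies in one component of $F_g-S$. This component meets~$Z$, so it contains no vertex of~$P$. Hence $D$ is disjoint from~$P$.

As $H$ is 3-connected, it has three disjoint $D$--$P$ paths. Lemma~\ref{lem:detour} gives $|D|\le2\lambda/3$, which settles the case $g=1$.

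Suppose that $g\ge2$ and $|D|\ge2\lambda/g$. By Lemma~\ref{lem:cover} for the scale $g/2$ and Menger's theorem, a set $S'$ of at most two vertices meets all $D$--$P$ paths in $F_{g/2}$. The set $B$ is inseparable in $F_{g/2}\supseteq F_g$, and $D$ has a vertex in $B\setminus S'$. So every vertex of $Z\setminus S'$ is connected to $D$ in $F_{g/2}-S'$. It follows that $S'$ meets all $Z$--$P$ paths in $F_{g/2}$, contrary to the choice of~$g$.

Thus~\eqref{eq:adm} holds. This finishes the proof of Theorem~\ref{thm:dec}.\qed

\section{Counting the busy pieces}\label{sec:count}

Call a node $s$ of $\TT$ \emph{busy} if every non-root node on the path from the root to~$s$, including $s$ itself, has a piece with at least six traverses. In particular, the root is busy.

\begin{theorem}\label{thm:busy}
We can compute a set $\HH$ of $k^{\Oh(1)}$ nodes of $\TT$ that contains all busy nodes.
\end{theorem}

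We describe each busy node by a string of $\Oh(\log k)$ bits, from which the node can be computed without knowing~$L$. Decoding all such strings then gives~$\HH$.

Fix a busy node, and let $s_0,\dots,s_d$ be the path to it from the root. We call the indices $0,\dots,d$ \emph{levels}. Write $C_j$ for the piece of~$s_j$ and $\nu_j$ for its label, and put $\nu_0=k$. By~\ref{D4},
\[
w:=\sum_{j=0}^d\log\nu_j=\Oh(\log k),\qquad d\le w.
\]
Let $r_j$ be the number of traverses of~$C_j$, and let $E_j$ be the set of their ends. Then $r_j\le|E_j|\le2r_j$ and $r_0\le k$.

A vertex $v\in\bigcup_jE_j$ is \emph{born} at the least level $b(v)$ with $v\notin C_{b(v)}$. Since the pieces are nested,
\begin{equation}\label{eq:interval}
v\in E_j\quad\Longrightarrow\quad v\in E_i\ \text{ for all $i$ with } b(v)\le i\le j .
\end{equation}
Let $\Lambda_0$ be a list of $N(A)$. For $j\ge1$, let $\Lambda_j$ list first $Y_{s_{j-1},\nu_j}$ and then $\sigma_{s_j}$. Then $|\Lambda_j|\le\nu_j$, and by~\ref{D2} every vertex born at level $j$ occurs in~$\Lambda_j$.

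\subsection{Jumps}

For $j\ge1$, let $\FF_j$ be the family of the pieces of all nodes of $\TT$ with label sequence $\nu_1,\dots,\nu_j$. These pieces are disjoint by~\ref{D1}. A pair of vertices of $E_j$ is \emph{tight at level~$j$} if it is tight in the sense of Lemma~\ref{lem:exchange} for $C_j\in\FF_j$.

\begin{definition}
A \emph{jump} from level $i$ to level $j>i$ is a pair $\{u,v\}\subseteq E_j$ that is tight at level~$j$, and in which each vertex is born at a level at most $i$ or belongs to $Y_{s_i,\nu_{i+1}}$.
\end{definition}

\begin{lemma}\label{lem:rank}
Let $\{u,v\}$ be a jump from $i$ to~$j$. Sort the descendants $t$ of $s_i$ that are reached by the labels $\nu_{i+1},\dots,\nu_j$ by non-increasing $d_{C_t}(u,v)$, breaking ties in any fixed way. Then the position of $s_j$ is at most $r_i\nu_{i+1}\cdots\nu_j+1$.
\end{lemma}
\begin{proof}
Applying~\ref{D3} repeatedly to the interiors of traverses shows that the pieces of these descendants have at most $r_i\nu_{i+1}\cdots\nu_j$ traverses in total. So at most this many of them meet~$L$. By tightness, at most one of the others can precede~$s_j$.
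\end{proof}

A jump thus has two costs: naming its vertices, and about $\log r_i$ bits for the position. We first show that the vertices for jumps of length one are cheap to name.

\begin{lemma}\label{lem:short}
There is a set $V_1$, with at most twelve vertices born at each level, that contains a jump from $j-1$ to $j$ for every $1\le j\le d$.
\end{lemma}
\begin{proof}
Assume $d\ge1$. For $j=d,d-1,\dots,0$ we choose a set $\QQ_j$ of at most six traverses of~$C_j$, with exactly six if $j\ge1$. Each member of $\QQ_{j+1}$ is a subpath of a traverse of~$C_j$. We put these traverses into $\QQ_j$ and fill it up arbitrarily. Let $V_1$ be the set of ends of all chosen traverses.

Suppose that $v$ is born at level $i$ and is an end of a member of~$\QQ_j$. This member is contained in a member of~$\QQ_i$, which has $v$ as an end because $v\notin C_i$. So at most twelve vertices of $V_1$ are born at level~$i$.

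For $j\ge1$, at most four members of $\QQ_j$ have an end in $\sigma_{s_j}$. Apply Lemma~\ref{lem:exchange} to two of the others. Each vertex of the resulting tight pair is born before level $j$ or lies in $Y_{s_{j-1},\nu_j}$.
\end{proof}

Using only these jumps could cost too much, since $\sum_j\log r_j$ may be much larger than~$w$. When $r_j$ is large, we look for a jump that starts early enough for the labels it passes to pay for $\log r_j$. Its younger vertex is cheap to name, because we can start the jump at the level where that vertex is born. The difficulty is the older vertex, and we deal with it by sampling.

Given a vertex set~$V_2$, say that a level $j\ge1$ is \emph{covered} if there is a pair $\{u,v\}$, tight at level~$j$ and with $b(u)\le b(v)$, such that
\begin{equation}\label{eq:covered}
r_j\le4\prod_{h=b(v)}^{j}\nu_h,\qquad\text{and}\qquad b(u)=b(v)\ \text{ or }\ u\in V_2 .
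\end{equation}

\begin{lemma}\label{lem:sample}
There is a set $V_2\subseteq\bigcup_jE_j$ such that
\[
\sum_{v\in V_2}\log\nu_{b(v)}\ +\sum_{j\text{ not covered}}\log r_j\ =\ \Oh(w).
\]
\end{lemma}
\begin{proof}
For each level~$i$, order the vertices born at $i$ by non-increasing value of the last level $j$ with $v\in E_j$. By~\eqref{eq:interval}, for every $j\ge i$ those belonging to $E_j$ form an initial segment of this order. Put the $y$-th vertex into $V_2$ with probability $y^{-3/2}$, independently for all vertices. In expectation fewer than three vertices are chosen per level, so the first sum has expectation at most~$3w$.

Fix $j\ge1$ with $r:=r_j\ge100$. We show that
\begin{equation}\label{eq:prob}
\Pr[\,j\text{ is not covered}\,]\le\exp(-r^{1/4}/90).
\end{equation}
Then every level contributes $\Oh(1)$ to the expectation of the second sum, and the lemma follows from $d\le w$.

Let $i^*\le j$ be the largest level such that more than $r/4$ vertices of $E_j$ are born at levels $i^*,\dots,j$. Then
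\[
r\le4\sum_{h=i^*}^j\nu_h\le4\prod_{h=i^*}^j\nu_h .
\]
Call a vertex of $E_j$ \emph{old} if it is born at a level at most~$i^*$. The inequality in~\eqref{eq:covered} holds whenever $v$ is old. In particular, if two old vertices born at the same level form a tight pair, then $j$ is always covered. We therefore assume that there is no such pair.

At most $r/4$ vertices of $E_j$ are not old, and each is an end of at most two traverses. So at least $r/2$ traverses of $C_j$ have two old ends; call these traverses old too.

A level is \emph{crowded} if more than $5\sqrt r$ vertices of $E_j$ are born at it. As $|E_j|\le2r$, at most $\frac25\sqrt r$ levels are crowded. Let $U$ be the set of old vertices $u$ such that $b(u)$ is not crowded and $\{u,v\}$ is tight for some old $v$ with $b(v)>b(u)$. If $V_2$ meets~$U$, then $j$ is covered.

We claim that $|U|\ge r/8$. The \emph{type} of an old vertex is its birth level if that level is crowded, and the symbol $*$ otherwise. The type of an old traverse is the ordered pair of the types of its tail and head. Consider two old traverses of the same type. By Lemma~\ref{lem:exchange}, their tails or their heads form a tight pair, and the two vertices of this pair have the same type. They are born at different levels, so that type is~$*$. Hence the one born earlier belongs to~$U$.

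Thus the old traverses with no end in $U$ have distinct types. Their number is at most $(1+\frac25\sqrt r)^2\le r/4$. At least $r/4$ old traverses therefore have an end in~$U$, and the claim follows.

Each $u\in U$ is among the first $5\sqrt r$ vertices in the order of its birth level. It is therefore chosen with probability at least $(5\sqrt r)^{-3/2}$. The probability that $V_2$ misses $U$ is at most $\exp\bigl(-\frac r8(5\sqrt r)^{-3/2}\bigr)$, which gives~\eqref{eq:prob}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:busy}}

\paragraph{Choosing the jumps.}
Fix $V_1$ and $V_2$ as in Lemmas~\ref{lem:short} and~\ref{lem:sample}. We select jumps backwards, starting from $j=d$. If $j$ is covered by a pair $\{u,v\}$ with $b(u)\le b(v)<j$, use this pair as a jump from $b(v)$ to~$j$. Otherwise use the jump from $j-1$ to $j$ contained in~$V_1$. Continue from the start of the selected jump until level $0$ is reached.

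If a selected jump from $i$ to $j$ ends at a covered level, then in both cases $\log r_j\le2+\sum_{h=i}^j\log\nu_h$. Each level lies in at most two of the intervals $[i,j]$. Lemma~\ref{lem:sample} accounts for the jumps that end at levels which are not covered. Finally, every jump starts at level~$0$ or at the end of another jump. Together these facts give
\begin{equation}\label{eq:ranks}
\sum_{\text{selected jumps from $i$ to $j$}}(\log r_i+\log r_j)=\Oh(w).
\end{equation}

Let $V^*$ be the set of vertices in the selected jumps. A vertex of $V^*\setminus(V_1\cup V_2)$ is born at the level where one of its jumps starts. So at most two such vertices are born at each level, and
\begin{equation}\label{eq:names}
\sum_{v\in V^*}\log\nu_{b(v)}=\Oh(w).
\end{equation}

\paragraph{The description.}
We use a self-delimiting code in which an integer $z\ge0$ takes $\Oh(\log(z+2))$ bits. The description has three parts.
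\begin{enumerate}
\item The number $d$, the labels $\nu_1,\dots,\nu_d$, and one bit per level telling whether a selected jump ends there. This takes $\Oh(w)$ bits.
\item For each level~$h$, the number of vertices of $V^*$ born at $h$, and their positions in~$\Lambda_h$. We call the pair (level, position) the \emph{name} of a vertex. This takes $\Oh(w)$ bits by~\eqref{eq:names}.
\item For each selected jump from $i$ to~$j$, in increasing order of levels: a pointer to each of its two names, one bit per name telling whether this is its last use, and the position of $s_j$ in Lemma~\ref{lem:rank}.
\end{enumerate}
The pointers in part~3 refer to the list of \emph{active} names, namely those of level at most $j$ that are used by this or a later jump. The decoder knows this list from part~2 and the earlier last-use bits. By~\eqref{eq:interval}, every active name belongs to a vertex of~$E_j$, so the list has at most $2r_j$ entries. One jump therefore takes
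\[
\Oh\Bigl(\log r_j+\log r_i+\sum_{h=i+1}^j\log\nu_h\Bigr)
\]
bits. By~\eqref{eq:ranks}, the whole description has $\Oh(w)=\Oh(\log k)$ bits.

\paragraph{Decoding.}
Suppose that $s_0,\dots,s_i$ have been recovered and the next jump goes from $i$ to~$j$. The decoder knows $\Lambda_0,\dots,\Lambda_i$, as well as the initial part $Y_{s_i,\nu_{i+1}}$ of $\Lambda_{i+1}$. By the definition of a jump, this suffices to turn the two names into vertices $u,v$. The decoder computes $d_{C_t}(u,v)$ for the descendants $t$ in Lemma~\ref{lem:rank}, sorts them, and reads off $s_j$ together with its ancestors.

We run this procedure on all $k^{\Oh(1)}$ strings within the length bound and discard those that fail to decode. The nodes obtained form the set~$\HH$.\qed

\section{Marking the solution}\label{sec:marking}

We now prove Theorem~\ref{thm:rule}. For a node $s$ of~$\TT$, let $\partial_s$ be the union of $N(A)$ and all sets $Y_{t',\nu}\cup\sigma_t$, where $t$ is a non-root node on the path from the root to~$s$, with parent $t'$ and label~$\nu$. By~\ref{D2} and~\ref{D4}, we have $N(C_s)\subseteq\partial_s$ and $|\partial_s|\le k^{\Oh(1)}$. Compute $\HH$ by Theorem~\ref{thm:busy}, and put
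\[
Y^*=\bigcup_{s\in\HH}(\partial_s\cup X_s),\qquad F=G[A\setminus Y^*].
\]
Then $N(A)\subseteq Y^*$ and $|Y^*|\le k^{\Oh(1)}$. We mark $Y^*\cap A$. It remains to mark $V(L)\cap V(F)$.

\paragraph{Packing paths.}
For each pair of distinct vertices $u,v\in Y^*$, greedily choose up to $k^2$ paths as follows. In each round take the best $V(F)$-path from $u$ to $v$ whose interior avoids the paths already chosen for this pair, and stop if there is none. Let $X$ be the set of internal vertices of all chosen paths. Then $|X|\le k^3|Y^*|^2$.

\begin{claim}\label{cl:hit}
Every traverse of $V(F)$ meets~$X$.
\end{claim}
\begin{claimproof}
The ends of such a traverse $Q$ lie in~$Y^*$. If $Q$ avoided~$X$, then $k^2$ internally disjoint paths would have been chosen for its ends, each better than~$Q$. By~\eqref{eq:size}, the interior of one of them avoids~$L$. Using it in place of $Q$ gives a better cycle.
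\end{claimproof}

Take a Tutte decomposition $(T,\beta)$ of~$F$. For each vertex of $X$, select a node whose bag contains it, and close the selected set under lowest common ancestors. The resulting set $\BB$ has at most $2|X|$ nodes, and every component of $T-\BB$ has at most two neighbors in~$\BB$. Let $B^*$ be the union of the bags of~$\BB$. Since adhesions have size at most two, every component of $F-B^*$ has at most four neighbors in~$B^*$.

\paragraph{Marking inside the selected bags.}
Let $Z$ be the bag of a node of~$\BB$. If $|Z|\le3$, mark~$Z$. Otherwise, for each $s\in\HH$ and each child $t$ of $s$ with $Z\subseteq B_t$, mark $\sigma_t\cup\mk(C_t,\partial_t)$.

By~\ref{D2}, the piece of such a child contains one of any three fixed vertices of~$Z$. So by~\ref{D1}, there are at most three such children for each $s$ and each label. Labels are at most $k^{\Oh(1)}$, so in total we mark $k^{\Oh(1)}$ vertices.

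\begin{claim}\label{cl:bags}
All vertices of $V(L)\cap B^*$ are marked.
\end{claim}
\begin{claimproof}
Consider a selected bag $Z$ with $|Z|\ge4$. It is inseparable in~$F$. Suppose that $s$ is busy and $Z\subseteq B_s$; this holds at the root. Then $s\in\HH$, so $F$ avoids $\partial_s\cup X_s$. By~\ref{D2} we get $Z\subseteq C_s$, and the component of $F$ containing $Z$ lies in $C_s\setminus X_s$. Hence $Z$ is inseparable in $G[C_s\setminus X_s]$. By~\ref{D5}, some child $t$ of $s$ has $Z\subseteq B_t$.

Repeating this, we reach a node $t$ with $Z\subseteq B_t$ that is not busy but has a busy parent. Its piece has at most five traverses, all with ends in~$\partial_t$. By Lemma~\ref{lem:mark}, the set $V(L)\cap C_t$ is marked. So is $\sigma_t$, and $Z\subseteq C_t\cup\sigma_t$.
\end{claimproof}

\paragraph{Marking the remaining components.}
Let $R$ consist of $Y^*$ and all vertices marked so far. For each pair of distinct vertices $u,v\in R$, consider the components $D$ of $F-B^*$ that admit a $D$-path from $u$ to~$v$. Sort them by their best such path, the best first. For each of the first $k^2$ components~$D$, mark $\mk(D,R)$. Again we mark $k^{\Oh(1)}$ vertices.

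Let $D$ be a component of $F-B^*$ that meets~$L$. A traverse of $D$ with both ends in $Y^*$ would be a traverse of $V(F)$ avoiding $X\subseteq B^*$, contrary to Claim~\ref{cl:hit}. So every traverse of $D$ has an end among the at most four neighbors of $D$ in~$B^*$. Hence $D$ has at most eight traverses. Their ends lie in $Y^*\cup(V(L)\cap B^*)$, which is contained in $R$ by Claim~\ref{cl:bags}.

Take one of these traverses, with ends $u$ and~$v$. If $D$ were not among the first $k^2$ components for this pair, then by~\eqref{eq:size} one of those components would be disjoint from~$L$. Its best path from $u$ to $v$ could replace the traverse and give a better cycle. So $\mk(D,R)$ has been marked, and it contains $V(L)\cap D$ by Lemma~\ref{lem:mark}.

\paragraph{Wrap up.}
Let $M\subseteq A$ be the set of all marked vertices. It was computed from $G[N[A]]$ in time $(k+|A|)^{\Oh(1)}$. Its size is at most $k^c$ for an absolute constant~$c$, and this bound does not use the assumption on $\cir(G)$. Under that assumption we have shown $V(L)\cap A\subseteq M$, so the longest cycle $L$ survives the deletion of $A\setminus M$. This proves Theorem~\ref{thm:rule}, and with it Theorem~\ref{thm:main}.\qed

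\section{Conclusions}\label{sec:conc}

We have shown that \kPath and \kCycle admit polynomial Turing kernels on all undirected graphs. In particular, neither problem is WK[1]-hard unless every problem in WK[1] has a polynomial Turing kernel.

We made no attempt to optimize the exponent, and our proof gives a very large one. For a fixed excluded minor~$H$, the queries of size $\Oh_H(k^{24})$ in~\cite{JPW19} remain smaller than ours. How small can the exponent be made in general graphs?

Our kernel is adaptive, as its queries depend on earlier answers. Can one instead produce in polynomial time a list of instances of size $k^{\Oh(1)}$, such that the input is positive exactly when one of them is? Finally, the questions of~\cite{JPW19} about induced and directed paths in planar graphs are not addressed by our methods, because Lemma~\ref{lem:exchange} adds new paths to the solution and reverses a part of it.

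\end{document}
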